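\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\gsf}{g^{\rm sf}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Semi-flat asymptotics of wild Hitchin metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We will show that the hyperk\"ahler metric on a moduli space of meromorphic Higgs bundles is exponentially close to the semi-flat metric away from the discriminant, as predicted by Gaiotto, Moore and Neitzke. The rank, the genus and the orders of the poles are arbitrary.
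\end{abstract}

\maketitle

\section{Introduction}

The moduli spaces of solutions of Hitchin's equations on a curve carry natural hyperk\"ahler metrics \cite{Hit}, and this remains true when the Higgs field is allowed poles of any order \cite{BB}. These metrics are defined by solving a nonlinear partial differential equation and are almost never explicit.

On the other hand the same spaces are algebraic integrable systems, and the smooth part of an integrable system has an explicit hyperk\"ahler metric, the \emph{semi-flat} metric \cite{Fre}. Gaiotto, Moore and Neitzke \cite{GMN1,GMN2} conjectured that Hitchin's metric is obtained from it by adding a series of exponentially small corrections. The weak form of their conjecture says just that the two metrics are exponentially close when the Higgs field is large.

For Higgs fields without poles this is now understood. Mazzeo, Swoboda, Weiss and Witt \cite{MSWW} proved polynomial decay in rank two, Dumas and Neitzke \cite{DN} proved exponential decay along the rank two Hitchin section, and Fredrickson \cite{Fr} and Mochizuki \cite{Mo2} proved exponential decay in any rank. However the conjecture was formulated for Higgs fields \emph{with} poles, and there much less is known. Fredrickson, Mazzeo, Swoboda and Weiss \cite{FMSW} treated simple poles in rank two, and Chen and Li \cite{CL} treated higher order poles in rank two on the Riemann sphere. Recently Cao \cite{Cao} has obtained the asymptotics of the four-dimensional spaces with simple poles in ranks $3$, $4$ and $6$.

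A basic question is thus whether the conjecture holds for poles of any order in any rank. The usual method is to build approximate solutions by gluing local models at the branch points of the spectral curve. This is hard to carry out in general, since the branch points run into the poles at several different speeds.

The key observation here is that no approximate solutions are needed. Any solution of Hitchin's equations induces a \emph{flat} connection on the eigenline bundle of the Higgs field. (Formally it is the subleading term of the WKB expansion used in \cite{GMN2}.) The logarithms of its holonomies turn out to be harmonic functions on the moduli space. Their real parts control the difference between the two metrics, and they have zeros on every fibre of the integrable system. Such functions must be exponentially small.

To state the result, let $\M$ be a connected component, of complex dimension $2d>0$, of one of the moduli spaces of \cite{BB}. We assume throughout that
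\begin{center}
\emph{some Higgs bundle in $\M$ has a reduced irreducible spectral curve.}
\end{center}
Let $\pi:\M\to\B$ be the Hitchin map, taking a Higgs field of rank $n$ to the coefficients $b=(b_1,\ldots,b_n)$ of its characteristic polynomial. Let $\Delta\subset\B$ be the discriminant (see section \ref{sn: spectral}). Fix hermitian norms on the spaces of coefficients. For $b\in\B\setminus\Delta$ put
$$\rho=\max\{2,\|b_1\|,\|b_2\|^{1/2},\ldots,\|b_n\|^{1/n}\},$$
$$\delta=\min\Bigl\{1,\ \inf_{b'\in\Delta}\max_k\frac{\|b_k-b_k'\|}{\rho^k}\Bigr\},\qquad \Lambda=\log(\rho/\delta).$$
Thus $\rho$ is the size of the Higgs field and $\delta$ is its relative distance from the discriminant. Let $\ell$ be the semi-flat diameter of a connected component of $\pi^{-1}(b)$. Finally for $t\ge1$ let $g_t$ and $\gsf_t$ be the Hitchin and semi-flat metrics on $\M$ obtained after multiplying all the Higgs fields, including their polar parts, by $t$. (This is the radius parameter of \cite{GMN1}.)

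\begin{thm}\label{thm: main}
There are constants $c,C>0$, independent of $t$ and $b$, such that $c\le\ell\le C\Lambda^{1/2}$ and
$$\bigl|g_t-\gsf_t\bigr|_{\gsf_t}\le\exp\bigl(-c\,t\rho\delta/\ell\bigr)$$
on $\pi^{-1}(b)$ whenever $t\rho\delta\ge C\ell\Lambda^2$. The derivatives of $g_t-\gsf_t$ of each order satisfy the same bound, up to a constant factor.
\end{thm}

In particular the difference is $O(e^{-ct})$ over any compact subset of $\B\setminus\Delta$, which is the weak conjecture in its original large radius form.

One may instead fix $t=1$ and go to infinity in $\B$. In the weighted projective closure $\B$ has dimension $d-1$ at infinity and $\Delta$ has smaller dimension, so $\delta$ is bounded below in generic directions. The difference is then $O(e^{-c\rho})$ if the fibres keep bounded diameter, and it is always $O(e^{-c\rho/\sqrt{\log\rho}})$. Moreover the theorem continues to apply until $\delta$ is as small as $C\rho^{-1}(\log\rho)^{5/2}$.

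We do not determine the best constant $c$, nor the correction terms predicted in \cite{GMN1}, and the factor $\sqrt{\log\rho}$ is presumably an artefact of the method. As in \cite{BB} the polar parts are taken to be diagonal.

In real dimension four one obtains the following. (Boalch's conjecture, as stated in \cite{CL}, predicts such asymptotics. They have been studied family by family in \cite{FMSW,CL,Cao}.)

\begin{cor}\label{cor: alg}
If $\M$ is complete and of real dimension four, then it is flat or it is a gravitational instanton of type ALG or ALG$^*$, whatever the rank, the genus and the poles.
\end{cor}

The article is arranged as follows. Section 2 describes the rank one case, which motivates the rest. Section 3 recalls the moduli spaces, and section 4 describes their spectral data and defines the semi-flat metric. Section 5 then studies the flat connection on the spectral curve; everything there is an exact identity or an elementary consequence of one. Section 6 deduces the exponential decay, and section 7 treats the derivatives and the four-dimensional spaces. Two estimates on flat tori are proved in the appendix. The letters $c,C,N$ denote positive constants, independent of $t$ and $b$, which may change from line to line.

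\section{The rank one case}

Let $S$ be a compact Riemann surface. We represent classes in $H^1(S,\IC)$ by harmonic forms and use the Hodge norm $\|\sigma\|^2=\int_S\sigma\wedge*\bar\sigma$. If $f$ is a vector-valued function on a complex manifold, with complex structure $I$, we write
$$d''f(v)=\tfrac12\bigl(df(v)+i\,df(Iv)\bigr)$$
for the antilinear part of its derivative.

A rank one solution of Hitchin's equations on $S$ consists of a holomorphic one-form $\theta$ and a flat unitary connection $d+i\vartheta$. Hitchin's metric is
\begin{equation}\label{eq: sf}
\|\dot\theta\|^2+\|\dot\vartheta^{1,0}\|^2 .
\end{equation}
The class $y=[i\vartheta]$ of the connection is a multivalued function on the moduli space. The second complex structure $J$ exchanges the two summands of \eqref{eq: sf}, in the sense that $d''y(v)=d\theta(Jv)$.

We will see that this last equation holds exactly in any rank, with $S$ the spectral curve. The only change is that $y$ acquires a real part.

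\section{Wild Hitchin spaces}

Let $\Sigma$ be a compact Riemann surface and $Z\subset\Sigma$ a finite set. At each point of $Z$ fix a local coordinate $z$, a diagonal $n\times n$ matrix $\alpha$ of weights in $[0,1)$, and a diagonal polar part $\Phi_0=\sum_{k=1}^lB_k\,dz/z^k$. The trivial holomorphic bundle with Higgs field $\Phi_0$ and hermitian metric $|z|^{2\alpha}$ is a local solution of Hitchin's equations
$$\db_A\Phi=0,\qquad F_A+[\Phi,\Phi^*]=0.$$
Biquard and Boalch consider the irreducible solutions, on a hermitian bundle $(E,h)$ over $\Sigma\setminus Z$, which differ from these models by elements of certain weighted Sobolev spaces. The facts we need are as follows (see also \cite{Bo}, and \cite{Yo} for the algebraic structure).

\begin{thm}[\cite{BB}, Theorems 0.1 and 5.4 and sections 7--9]\label{thm: bb}
\ 

1) The moduli space of such solutions is a hyperk\"ahler manifold. Its tangent vectors are the harmonic pairs $v=(\dot A,\dot\Phi)$ of $\End E$-valued forms of types $(0,1)$ and $(1,0)$, and
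$$\langle v_1,v_2\rangle=i\int_\Sigma\tr\bigl(\dot A_2^*\wedge\dot A_1+\dot\Phi_1\wedge\dot\Phi_2^*\bigr),\quad Iv=iv,\quad Jv=(\dot\Phi^*,-\dot A^*).$$
Any admissible pair with $\db_A\dot\Phi+[\dot A,\Phi]=0$ is the sum of its orthogonal projection to the harmonic pairs and a pair $(\db_As,[\Phi,s])$ with $s$ bounded.

2) Filtering sections by growth makes $E$ a parabolic bundle on $\Sigma$. In a suitable holomorphic frame near a point of $Z$, the metric $h$ is mutually bounded with $|z|^{2\alpha}$ and $d_A-(d+\alpha\,dz/z)$ is square integrable. The eigenvalues of $\Phi$ differ from those of $\Phi_0$ by $o(1)\,dz/z$.

3) In the complex structure $I$ this identifies the moduli space with the algebraic variety of stable parabolic Higgs bundles of parabolic degree zero and the given local types. The metric $h$ is the critical point of Donaldson's functional, and is unique up to scale.
\end{thm}

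Let $\M$ be a component of this variety, and let $\B$ be the Zariski closure of its image in the vector space of characteristic polynomials. The map $\Phi\mapsto t\Phi$ identifies $\M$ with a component of the moduli space with polar parts $t\Phi_0$, and $g_t$ is the metric pulled back from there.

From now on we fix $t$ and write $g=g_t$ and $|v|^2=g(v,v)$. The symbols $(A,\Phi)$ will refer to the solution with polar parts $t\Phi_0$, so that $b$ is the characteristic polynomial of $\Phi/t$. We need just one estimate for these solutions.

\begin{lem}\label{lem: lip}
For any tangent vector $v$ we have $\|db_k(v)\|\le Ct^{-1}\rho^{k-1}|v|$.
\end{lem}

\begin{proof}
Fix discs $U\Subset U'\Subset\Sigma\setminus Z$. The eigenvalues of $\Phi$ on $U'$ are $O(t\rho)$. By Simpson's estimate (in the form of \cite{Mo1}, Proposition 2.1), if the eigenvalues of a solution are bounded by $m$ on $U'$ then $|\Phi|\le C(1+m)$ on $U$. Hence $|\Phi/t|\le C\rho$ on $U$. Since $b_k$ is an invariant polynomial of degree $k$ in $\Phi/t$, we get $|\dot b_k|\le Ct^{-1}\rho^{k-1}|\dot\Phi|$ pointwise on $U$. Finally the $L^2(U)$ norm is equivalent to $\|\cdot\|$ on the finite dimensional space of coefficients.
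\end{proof}

\section{Spectral curves and the semi-flat metric}\label{sn: spectral}

By assumption the spectral curve of a generic $b\in\B$ is reduced and irreducible. Let $p:S\to\Sigma$ be its normalised compactification. Let $\Sigma^\circ\subset\Sigma\setminus Z$ be the set where the eigenvalues are distinct, and put $S^\circ=p^{-1}(\Sigma^\circ)$.

By the \emph{discriminant} we mean any proper Zariski closed subset $\Delta\subset\B$ whose complement $\B'$ is smooth and has the following properties:

$\bullet$ the spectral curves over $\B'$ are reduced and irreducible, and the curves $S$ form a smooth family,

$\bullet$ locally over $\B'$ the points of $\Sigma\setminus\Sigma^\circ$ and of $S\setminus S^\circ$ form disjoint sections, along which the ramification indices of $p$ are constant,

$\bullet$ $\M'=\pi^{-1}(\B')\to\B'$ is a submersion and a topological fibre bundle.

\noindent
Each property holds over a dense Zariski open set, so such a $\Delta$ exists.

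Fix a point of $\M'$. On $S^\circ$ the field $p^*\Phi$ has a tautological eigenvalue $\theta$, with holomorphic spectral projector $\Pi$. We can pass between forms on $S^\circ$ and $\End E$-valued forms on $\Sigma^\circ$ by setting
$$\wh\beta=\sum_{\text{sheets}}\beta\,\Pi,\qquad \ab(a)=\tr(\Pi\,p^*a),\qquad\text{so that}\quad \int_\Sigma\tr(a\wedge\wh\beta)=\int_S\ab(a)\wedge\beta .$$
For a tangent vector $v=(\dot A,\dot\Phi)$ let $Pv=\ab(\dot\Phi)$. This is the variation $\dot\theta$ of the eigenvalue, so the kernel of $P$ is the vertical space $V=\ker d\pi$.

\begin{lem}
The form $Pv$ extends holomorphically to $S$.
\end{lem}

\begin{proof}
Away from $Z$, $\theta$ is the restriction of a holomorphic one-form $\Theta$ on the total space of the family of curves, pulled back from $T^*\Sigma$. Then $Pv$ is the restriction to $S$ of the contraction of $d\Theta$ with any local lift of $d\pi(v)$, which is holomorphic. Near a point over $Z$ write $z=w^e$. By Theorem \ref{thm: bb}, $\theta$ differs from a fixed diagonal entry of $t\Phi_0$ by a form which is holomorphic in $w$. Now differentiate at fixed $w$.
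\end{proof}

Let $\beta$ be a compactly supported $(0,1)$-form on $S^\circ$. Since $\wh\beta$ commutes with $\Phi$, the pairs $(\db_A+\lambda\wh\beta,\Phi)$ form a path of Higgs bundles. Let $\xi_\beta$ be its tangent vector, which is the harmonic projection of $(\wh\beta,0)$. Theorem \ref{thm: bb} gives
\begin{equation}\label{eq: pairing}
\langle\xi_\beta,v\rangle=i\int_S\ab(\dot A^*)\wedge\beta=-i\int_SPJv\wedge\beta
\end{equation}
for all $v$. In particular $\xi_\beta$ depends only on the class of $\beta$ in $H^{0,1}(S)$.

\begin{prop}\label{prop: fibres}
The bundle $E$ is the direct image of a line bundle $L$ on $S$, and each step of its parabolic filtration is the direct image of a subsheaf of $L$. Each fibre of $\M'\to\B'$ is a finite union of $\Pic^0(S)$-torsors, and $\beta\mapsto\xi_\beta$ identifies $H^{0,1}(S)$ with $V$.
\end{prop}

\begin{proof}
Let $z_0\in\Sigma\setminus\Sigma^\circ$, let $\psi$ be a holomorphic function near $p^{-1}(z_0)$, and let $\chi$ be a cut-off function equal to $1$ near $p^{-1}(z_0)$. For $\beta=\db(\chi\psi)$ we have $\xi_\beta=0$. Hence $\wh\beta=\db_As$ for some bounded $s$ commuting with $\Phi$. Thus $s=\wh f$ for a bounded function $f$ on $S^\circ$, and $f-\chi\psi$ is holomorphic and so constant. It follows that $\wh\psi$ is bounded near $z_0$, and so preserves $E$ and its filtration. These sheaves are therefore $p_*\cO_S$-modules, torsion-free of rank one.

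The subsheaves of $L$ which occur are given by divisors between $0$ and $p^*Z$, so there are finitely many possibilities. Once they are fixed, the Higgs bundle determines $L$ and is determined by it. Twisting $L$ by $\Pic^0(S)$ does not change the local types or the degree, and stability is automatic as the spectral curve is irreducible. The vector fields $\xi_\beta$ generate this action.
\end{proof}

In particular $\M'\to\B'$ is proper. By \eqref{eq: pairing}, $P$ maps onto $H^{1,0}(S)$ and $V^\perp=JV$, so $S$ has genus $d$. Define a second norm on $H^{1,0}(S)$ by
$$|\sigma|_*=\sup_{\beta}\ \Bigl|\int_S\sigma\wedge\beta\Bigr|\Big/|\xi_\beta| .$$
Then \eqref{eq: pairing} says that $|PJv|_*$ is the length of the projection of $v$ to $V$. Applying this also to $Jv$ we find
\begin{equation}\label{eq: metric}
|v|^2=|Pv|_*^2+|PJv|_*^2 .
\end{equation}

Now we can define the semi-flat metric. A point $q\in S\setminus S^\circ$ with ramification index $e$ gives a local summand of $E$ of rank $e$. Put
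$$r_q=(\text{the sum of the weights of this summand})-\frac{e-1}2,$$
the weights being zero if $p(q)\notin Z$. By Riemann--Hurwitz $\deg L+\sum r_q$ is the parabolic degree of $E$, which is zero. Hence $L$ has a unique logarithmic connection $\nabla^0$ with residues $r_q$ and unitary monodromy. (Its direct image is the usual limiting configuration.) Write its holonomy as $\exp(-i\vartheta)$. The local monodromies are locally constant on $\M'$, so $d\vartheta$ takes values in $H^1(S,\IR)$. The semi-flat metric is given by the formula \eqref{eq: sf}:
$$\gsf(v,v)=\|Pv\|^2+\|d\vartheta(v)^{1,0}\|^2 .$$

\section{A flat connection on the spectral curve}

Over $S^\circ$ we identify $L$ with the image of $\Pi$ and define
$$\nabla=\Pi\circ p^*d_A .$$
Note that $\Pi$ is the holomorphic projector and not the orthogonal one, so $\nabla$ need not be unitary.

\begin{prop}
The connection $\nabla$ is flat, and $\nu=\nabla-\nabla^0$ is a holomorphic one-form on $S$.
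\end{prop}

\begin{proof}
The curvature of $\nabla$ is
\begin{equation}\label{eq: curv}
\tr(\Pi F_A)+\tr(\Pi\,d_A\Pi\wedge d_A\Pi).
\end{equation}
The first term is $-\tr(\Pi[\Phi,\Phi^*])$, which vanishes as $\Pi$ commutes with $\Phi$. The second vanishes as $d_A\Pi$ has type $(1,0)$. Thus $\nabla$ is a holomorphic connection on $S^\circ$, and we must show that it has logarithmic poles with residues $r_q$.

Let $z$ be a coordinate centred at $z_0\in\Sigma\setminus\Sigma^\circ$, and put $\alpha=0$ if $z_0\notin Z$. Trivialise $L$ near $p^{-1}(z_0)$ and let $\nabla'$ be the trivial connection. Then $p_*\nabla'$ is a logarithmic connection on $E$. On the summand where $z=w^e$, its residue $T$ is diagonal in the basis $1,w,\ldots,w^{e-1}$, with eigenvalues $0,1/e,\ldots,(e-1)/e$. By Theorem \ref{thm: bb}
$$d_A-p_*\nabla'=a+B\,dz/z,$$
where $a\in L^2$ and $B$ is holomorphic with $B(z_0)=\alpha-T$. Applying $\ab$ to this form gives $\nabla-\nabla'$. Hence for any holomorphic function $\psi$ near $p^{-1}(z_0)$, and any small $r$,
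$$\sum_{q\in p^{-1}(z_0)}\Res_q\psi(\nabla-\nabla')=\frac1{2\pi i}\oint_{|z|=r}\tr(\wh\psi a)+\tr\bigl(\wh\psi(z_0)(\alpha-T)\bigr).$$
Now $\wh\psi$ is bounded and $\int_0\bigl(\oint_{|z|=r}|a|\bigr)^2dr/r$ is finite. So the integral on the right, which is independent of $r$, is zero.

Suppose $\psi$ vanishes on $p^{-1}(z_0)$. Then $\wh\psi(z_0)$ is strictly triangular in the basis above, so $\tr(\wh\psi(z_0)T)=0$. It is also nilpotent and preserves the parabolic flag, on whose graded pieces $\alpha$ is scalar, so $\tr(\wh\psi(z_0)\alpha)=0$. Thus $\nabla-\nabla'$ has at most simple poles. Taking $\psi$ to be $1$ near $q$ and $0$ near the other points gives the residue $r_q$.
\end{proof}

Let $y=i\vartheta+[\nu]$, so that $\nabla$ has holonomy $\exp(-y)$, and let
$$u=\re y=\re[\nu]\in H^1(S,\IR),\qquad\text{so that}\qquad \nu=u+i*u.$$
We differentiate these classes using the Gauss--Manin connection. For $\eta\in H^1(S,\IZ)$ put $u_\eta=\int_Su\wedge\eta$. This is a real function, well defined over any simply connected open subset of $\B'$.

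\begin{prop}\label{prop: harmonic}
We have $d''y(v)=PJv$, and each function $u_\eta$ is harmonic.
\end{prop}

\begin{proof}
Take a path of solutions whose derivative is the harmonic pair $v$. Then $d_A$ varies by $\dot A-\dot A^*$. Applying \eqref{eq: curv} on the product of the path with a loop $\gamma$ in $S^\circ$ shows that the period of $dy(v)$ over $\gamma$ is
$$\oint_\gamma\ab(\dot A)-\ab(\dot A^*)+\tr\bigl(\Pi[\dot\Pi,d_A\Pi]\bigr).$$
Since $\dot\Pi$ is complex linear in $\dot\Phi$, the only antilinear term is $-\ab(\dot A^*)=PJv$.

Thus if $y_\gamma$ and $a_\gamma$ are the periods of $y$ and $\theta$, we have $\db y_\gamma=da_\gamma\circ J$. The divergence of the right-hand side is the contraction of the Hessian of $a_\gamma$ with the parallel skew tensor $J$, which is zero. Hence $\db^*\db y_\gamma=0$, and since $g$ is K\"ahler $y_\gamma$ and its real part are harmonic.
\end{proof}

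Next we check that $\nu$ controls the metric. Since $H^{1,0}$ is a holomorphic subbundle of $H^1$, $d''\nu$ takes values in it, and hence so does $i\,d''\vartheta=PJ-d''\nu$. As $\vartheta$ is real this means that $d''\vartheta=(d\vartheta)^{1,0}$. Therefore
\begin{equation}\label{eq: sf2}
\gsf(v,v)=\|Pv\|^2+\|PJv-d''\nu(v)\|^2 .
\end{equation}
Now represent $\beta\in H^{0,1}(S)$ by a harmonic form. The flow of $\xi_\beta$ twists $\nabla^0$ by $d+\lambda(\beta-\bar\beta)$, so $i\,d''\vartheta(\xi_\beta)=-\bar\beta$. Using \eqref{eq: pairing} we get
\begin{equation}\label{eq: vertical}
PJ\xi_\beta=-\bar\beta+d''\nu(\xi_\beta),\qquad |\xi_\beta|^2=\|\beta\|^2-i\int_Sd''\nu(\xi_\beta)\wedge\beta .
\end{equation}

\begin{lem}\label{lem: compare}
Suppose that at some point $\|d''\nu(v)\|\le\eps|v|$ for all $v$, with $\eps$ sufficiently small. Then $|g-\gsf|_{\gsf}\le C\eps$ at that point.
\end{lem}

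\begin{proof}
By \eqref{eq: vertical}, $|\xi_\beta|=(1+O(\eps))\|\beta\|$. By duality $|\sigma|_*=(1+O(\eps))\|\sigma\|$. Now compare \eqref{eq: metric} with \eqref{eq: sf2}.
\end{proof}

The remaining identity fixes the constants of integration.

\begin{prop}\label{prop: zero}
Each function $u_\eta$ has a zero on every connected component of every fibre of $\M'\to\B'$.
\end{prop}

\begin{proof}
Choose a smooth map $k:S\to U(1)$, equal to $1$ near $S\setminus S^\circ$, such that $k^{-1}dk/2\pi i$ represents $\eta$. We denote this form by $\eta$ too, and put $\beta=k^{-1}\db k$. Starting at any point of the fibre, the Higgs bundles $(\db_\lambda,\Phi)$ with $\db_\lambda=\db_A+\lambda\wh\beta$ form a closed loop $x_\lambda$, since $\wh k^{-1}\db_\lambda\wh k=\db_{\lambda+1}$.

Choose a hermitian metric $h_*$ on $E$ which equals $h$ near $Z$, and for which the eigenlines are orthogonal over the image of the support of $k-1$. Then $\wh k$ is $h_*$-unitary. Write $\mu_\lambda(h')=F+[\Phi,\Phi^*]$, computed from $\db_\lambda$ and a metric $h'$. Donaldson's functional (cf. \cite{Si}, section 5) is
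$$\mathcal D_\lambda(h_*e^s)=\int_0^1d\sigma\int_\Sigma i\tr\bigl(s\,\mu_\lambda(h_*e^{\sigma s})\bigr).$$
It is scale invariant, since the parabolic degree is zero. Let $h_\lambda$ be the metric solving Hitchin's equations for $x_\lambda$. Once normalised it depends smoothly on $\lambda$, by the implicit function theorem. Thus $K(\lambda)=\mathcal D_\lambda(h_\lambda)$ is a smooth function, and it has period $1$ because $\wh k$ is unitary.

Since $h_\lambda$ is a critical point, $K'$ may be computed by differentiating $\mathcal D_\lambda$ with the metric held fixed. Let $\partial_{h'}$ be the $(1,0)$ part of the Chern connection of $(\db_\lambda,h')$. The $\lambda$-derivative of $\mu_\lambda(h')$ is $\partial_{h'}\wh\beta-\db_\lambda\wh\beta^*$, which has compact support. Also, along $h'=h_*e^{\sigma s}$, the $\sigma$-derivative of $\partial_{h'}$ is $\partial_{h'}s$. Integrating by parts gives
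$$K'(\lambda)=-2\re\ i\int_\Sigma\tr\bigl((\partial_{h_\lambda}-\partial_{h_*})\wedge\wh\beta\bigr)=4\pi\re\int_S\ab(\partial_{h_\lambda}-\partial_{h_*})\wedge\eta .$$
Here $\ab(\partial_{h_\lambda}-\partial_{h_*})$ is the difference between $\nabla$ and the projection of the Chern connection of $h_*$, and the latter is unitary on the support of $\eta$. So its real part there is the real part of the connection form of $\nabla$ in any $h_*$-unit frame of $L$. That is a closed form on $S^\circ$ representing $u$. Hence $K'(\lambda)=4\pi u_\eta(x_\lambda)$, and Rolle's theorem completes the proof.
\end{proof}

\section{Exponential decay}

We begin with some crude bounds from algebraic geometry. Each component of a fibre is, up to a fixed scale, the flat torus $H^1(S,\IR)/H^1(S,\IZ)$, whose lattice has covolume one. Hence $\ell\ge c$. Moreover $\ell$ is comparable to the least bound for the norms of $2d$ independent integral classes.

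\begin{lem}\label{lem: growth}
We have $\ell\le C\Lambda^{1/2}$ and $|\xi_\beta|\le(\rho/\delta)^N\|\beta\|$.
\end{lem}

\begin{proof}
Choose a smooth projective compactification of $\B'$ whose boundary has normal crossings. Cover it by finitely many small charts, in which the boundary is $f=s_1\cdots s_m=0$. The function $\delta/\rho$ is semialgebraic and extends continuously by zero to the boundary. So \L ojasiewicz's inequality gives $|f|\ge(\delta/\rho)^N$.

By the nilpotent orbit theorem \cite{Sch}, on a ramified cover of such a chart the period matrix of $S$ in a suitable symplectic basis is
$$\tau=\frac1{2\pi i}\sum N_j\log s_j+(\text{holomorphic}),$$
with $N_j\ge0$ and $Y=\im\tau\ge c$. The class with periods $(m_A,m_B)$ has squared norm $|m_B-\tau m_A|^2_{Y^{-1}}$. For the basis vectors this is $O(1+|\log|f||)$ on each sector, which gives the first bound.

The form $Pv/t$ depends algebraically on $d\pi(v)\in T\B'$ and does not otherwise involve $t$. Its periods have moderate growth, by regularity of the Gauss--Manin connection \cite{De}. With the bilinear relations and \L ojasiewicz's inequality this gives $\|Pv\|\le t(\rho/\delta)^N\|d\pi(v)\|$. Lemma \ref{lem: lip} then gives $\|Pv\|\le(\rho/\delta)^N|v|$, and the second bound follows from \eqref{eq: pairing}.
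\end{proof}

Since $g$ is Ricci-flat we may use the gradient estimate of Cheng and Yau \cite{CY}. If $f$ is harmonic on a relatively compact ball $B(x,r)$, then
\begin{equation}\label{eq: cy}
|df(x)|\le Cr^{-1}\sup|f|,\qquad\text{and}\qquad |df(x)|\le Cr^{-1}f(x)\quad\text{if $f>0$},
\end{equation}
where $C$ depends only on the dimension.

\begin{proof}[Proof of Theorem \ref{thm: main}, apart from the derivatives]
Fix $x\in\pi^{-1}(b)$. The numbers $\rho,\delta,\Lambda,\ell$ will refer to $b$. The set
$$\{b'\in\B\ \bigl\vert\ \|b_k'-b_k\|\le\tfrac12\delta\rho^k\text{ for all }k\}$$
is a compact subset of $\B'$, on which $\rho(b')$ is comparable to $\rho$ and $\delta(b')\ge c\delta$. By Lemma \ref{lem: lip} the ball $B(x,4R)$ lies over this set, and so is relatively compact in $\M'$, where
$$R=c_0\,t\rho\delta$$
for a suitable constant $c_0$. We pull $\M'$ back to the universal cover of $\B'$, so that the functions $u_\eta$ are single valued. The ball of radius $4R$ there is again relatively compact. In this proof ``fibre'' will mean a connected component of a fibre. By hypothesis we may take $R/(\ell\Lambda^2)$ to be as large as we please.

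\smallskip\noindent{\bf Variation of the Hodge norm.}
Let $\tau$ be the period matrix and $Y=\im\tau$. For any nonzero real vector $e$ the function $e^TYe$ is positive and harmonic. As $\tau$ is holomorphic, \eqref{eq: cy} gives
\begin{equation}\label{eq: tau}
\|Y^{-1/2}\,d\tau(v)\,Y^{-1/2}\|\le C|v|/R\qquad\text{on }B(x,2R).
\end{equation}
Thus on this ball the Hodge norms are uniformly equivalent, and the derivative of the Hodge star is $O(1/R)$. Choose independent classes $\eta_1,\ldots,\eta_{2d}\in H^1(S,\IZ)$ of norm at most $C\ell$, and write $u_j=u_{\eta_j}$. They span a lattice of covolume at least one. So Cramer's rule and the formula $\nu=u+i*u$ give
\begin{equation}\label{eq: dnu}
\|d\nu\|\le C\ell^{2d}\max_j\bigl(|u_j|+|du_j|\bigr)\qquad\text{on }B(x,2R).
\end{equation}

\smallskip\noindent{\bf Crude bounds on the fibres.}
Let $F$ be a fibre meeting $B(x,2R)$. Its flat metric is $\gsf(\xi_\beta,\xi_\beta)=\|\beta\|^2$, of diameter at most $C\ell$. By Lemma \ref{lem: growth}, $g|_F\le M\gsf|_F$ with $M=e^{C\Lambda}$. The last term of \eqref{eq: vertical} is the derivative of a function on $F$ along a constant vector field, so $|\xi_\beta|^2$ has mean value $\|\beta\|^2$. Lemma \ref{lem: diam} of the appendix now shows that the $g$-diameter of $F$ is at most
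$$D=C\ell\Lambda .$$
Next \eqref{eq: pairing} gives $\|PJ\xi_\beta\|\le M\|\beta\|$, and so $\|d''\nu(\xi_\beta)\|\le2M\|\beta\|$ by \eqref{eq: vertical}. By Lemma \ref{lem: osc} the oscillation of $\nu$ on $F$ is at most $C\ell M$. Since $u_j$ has a zero on $F$, we conclude that $|u_j|\le C\ell^2M\le e^{C\Lambda}$ on $B(x,2R)$.

\smallskip\noindent{\bf Iteration.}
Let $m(r)$ be the supremum of $|u_j|$ on $B(x,r)$. By Proposition \ref{prop: zero} any point of this ball is within distance $D$ of a zero of $u_j$. Hence Proposition \ref{prop: harmonic} and \eqref{eq: cy} give
$$m(r)\le D\sup_{B(x,r+D)}|du_j|\le\frac C\kappa\,m\bigl(r+(\kappa+1)D\bigr)$$
whenever $r+(\kappa+1)D\le2R$. Taking $\kappa=2C$ and iterating, we find
$$m(R)\le e^{C\Lambda-cR/D}.$$
By \eqref{eq: cy} and \eqref{eq: dnu} a bound of the same form holds for $\|d\nu\|$ on $B(x,R/2)$. Now $R/D$ is as large a multiple of $\Lambda$ as we please. So Lemma \ref{lem: compare} shows that $g\le2\gsf$ on $B(x,R/2)$, and also $|u_j|\le1$ there.

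\smallskip\noindent{\bf Second iteration.}
Since $D<R/4$, any fibre meeting $B(x,R/4)$ lies in $B(x,R/2)$, and so in fact has $g$-diameter at most $C\ell$. Repeat the iteration on $B(x,R/4)$ with $C\ell$ in place of $D$. This gives $|u_j|\le Ce^{-cR/\ell}$ on $B(x,R/8)$, and hence
\begin{equation}\label{eq: final}
|g-\gsf|_{\gsf}\le C\ell^{2d}e^{-cR/\ell}\qquad\text{on }B(x,R/16).
\end{equation}
Finally $\ell\le C\Lambda^{1/2}$ and $R/\ell$ is a large multiple of $\Lambda^2$, so the factor $C\ell^{2d}$ can be absorbed by decreasing $c$.
\end{proof}

\section{Derivatives and four-dimensional spaces}

To pass to derivatives we use the standard coordinates for a semi-flat metric, which is itself hyperk\"ahler \cite{Fre}. Suppose the $\gsf$-ball of radius $r$ about $x$ is relatively compact in $\M'$. Choose a real symplectic basis of $H_1(S,\IR)$ in which $\tau(x)$ is $i$ times the identity. Let $a$ be the vector of $A$-periods of $\theta$, and let $\vartheta_A,\vartheta_B$ be the periods of $\vartheta$, all normalised to vanish at $x$. Then $a$ and $w=\vartheta_B-\tau\vartheta_A$ are local holomorphic coordinates, $\tau$ is a holomorphic function of $a$, and
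$$\gsf=2\,|da|_Y^2+\tfrac12\,\bigl|dw-d\tau\,Y^{-1}\im w\bigr|^2_{Y^{-1}} .$$
The proof of \eqref{eq: tau} applies equally to $\gsf$. By lifting radial paths it follows that the inverse of this chart extends to a holomorphic immersion of a Euclidean ball of radius $cr$, on which $\gsf$ is uniformly equivalent to the Euclidean metric. Cauchy's estimates show that the $k$th derivatives of $\gsf$ are $O(r^{-k})$ on a smaller ball. In particular
\begin{equation}\label{eq: rm}
|{\rm Rm}(\gsf)|(x)\le Cr^{-2}.
\end{equation}

\begin{proof}[End of the proof of Theorem \ref{thm: main}]
Take $r=R/32$, so that \eqref{eq: final} holds on the coordinate ball. There $g$ is a Ricci-flat K\"ahler metric uniformly equivalent to the Euclidean one. All the derivatives of such a metric are bounded on a concentric unit ball, by the interior estimates of Calabi and Evans--Krylov (see e.g. \cite{SW}). Interpolating between these bounds and \eqref{eq: final} bounds each derivative of $g-\gsf$ at $x$ by a constant times the square root of the right-hand side of \eqref{eq: final}. It remains only to halve $c$.
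\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: alg}]
Take $t=1$. Now $\B$ is an affine curve and $\Delta$ is finite, so $\delta\ge c$ near infinity. Choose a component $X$ of the preimage in $\M$ of an end of $\B$. It fibres in elliptic curves over a finite cover of that end, which we identify with a region $|\zeta|>C$ of the plane. There $\rho$ is comparable to a positive power of $|\zeta|$. By Theorem \ref{thm: main}, $g-\gsf$ and its derivatives decay faster than any power of $|\zeta|$.

By the behaviour of the periods of a degenerating elliptic curve, the metric $\|\dot\theta\|^2$ on the base is uniformly equivalent to
$$|\zeta|^{2\beta-2}(\log|\zeta|)^k\,|d\zeta|^2$$
for some rational $\beta$ and some $k\in\{0,1\}$. By Lemma \ref{lem: lip}, $\rho$ is Lipschitz for $g$. So distances grow at least like a power of $|\zeta|$, which forces $\beta>0$. The distance $r$ from a base point is then comparable to $|\zeta|^\beta(\log|\zeta|)^{k/2}$. The fibres have constant area and diameter $O(\sqrt{\log r})$, so $X$ has quadratic volume growth. By \eqref{eq: rm} the curvature of $g$ on $X$ is $O(r^{-2})$, and so is square integrable.

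If $\M$ is not flat then it has only one end, by the Cheeger--Gromoll splitting theorem, and so the complement of $X$ is compact. Sun and Zhang \cite{SZ} prove that a complete non-compact non-flat hyperk\"ahler four-manifold with square integrable curvature has type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$. These have volume growth of orders $4,3,2,2,1$ and $4/3$ respectively, so only ALG and ALG$^*$ are possible.
\end{proof}

\appendix
\section{Two estimates on flat tori}

Let $F$ be the quotient of $\IC^d$ by a lattice, with its Euclidean metric $g_0$, and suppose that its diameter is at most $l$. We regard functions on $F$ as periodic functions on $\IC^d$. The constants below depend only on $d$ and on the dimension of the target; in particular they do not depend on the lattice. The first proof is a Morrey type argument, of the kind used for K\"ahler metrics in \cite{Li}.

\begin{lem}\label{lem: diam}
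Let $g$ be a K\"ahler metric on $F$ whose average under translations is $g_0$. If $g\le Mg_0$ with $M\ge2$, then the $g$-diameter of $F$ is at most $Cl\log M$.
\end{lem}

\begin{proof}
Let $e(r)$ be the mean of $\tr_{g_0}g$ over a Euclidean ball of radius $r$ with a given centre. A ball of radius $2l$ is covered by Voronoi cells lying in the concentric ball of radius $4l$, so $e(2l)\le C$. The K\"ahler form is closed and positive, so $r^2e(r)$ is non-decreasing by Lelong's monotonicity formula. Hence $e(r)\le Cl^2/r^2$ for $r\le2l$.

Let $f$ be $1$-Lipschitz for $g$, so that $|df|^2_{g_0}\le\tr_{g_0}g$. By Poincar\'e's inequality the means of $f$ over a ball of radius $r\le2l$, and over any ball of radius $r/2$ inside it, differ by at most $Cr\,e(r)^{1/2}\le Cl$. After $O(\log M)$ halvings the radius is below $l/\sqrt M$, and on such a ball $f$ oscillates by at most $2l$. Any two points of $F$ have lifts within distance $l$ of each other, so $\osc f\le Cl\log M$. Now take $f$ to be a distance function.
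\end{proof}

\begin{lem}\label{lem: osc}
If $\nu$ is a smooth vector-valued function on $F$ with $|\db\nu|\le M$, then $\osc\nu\le ClM$.
\end{lem}

\begin{proof}
Take two points within distance $l$ of each other. In the complex line through them take the disc of radius $\kappa l$ about the first, with $\kappa\ge2$. By the Cauchy--Pompeiu formula $\nu$ is, on this disc, the sum of a holomorphic function and a function bounded by $C\kappa lM$. Applying Cauchy's estimate to the holomorphic part gives
$$\osc\nu\le\frac C\kappa\osc\nu+C\kappa lM,$$
and we take $\kappa=2C$.
\end{proof}

\end{document}
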